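\documentclass[a4paper,11pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{rmk}[Theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}
\newcommand{\cT}{\mathcal T}
\newcommand{\cR}{\mathcal R}
\newcommand{\One}{\mathbf 1}
\newcommand{\dmu}{\operatorname{div}_\mu}
\newcommand{\step}[1]{\medskip\noindent\underline{\em Step #1.}\ }

\title{Long-time tails in particle fluids with alignment}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the Alder--Wainwright divergence of two-dimensional transport coefficients for a fluid of interacting particles in the continuum. The particles obey Newton's law with a soft repulsive potential, at a fixed small density. They are also subject to a momentum-conserving alignment force of arbitrary strength and to the matching thermal noise, as in dissipative particle dynamics. In two dimensions the Green--Kubo integrals for self-diffusion and shear viscosity both diverge, at least like $\log\log t$ and at most like $\log t$. In higher dimensions both are bounded. The main tools are a multiscale inversion of the alignment operator modulo the conserved momenta, and a lift of incompressible flows to flows of configurations that almost preserve the Gibbs measure.
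\end{abstract}

\section{Introduction}

The Navier--Stokes description of a fluid presupposes that its transport coefficients, which are time integrals of equilibrium correlations, are finite. In 1970 Alder and Wainwright \cite{AW70} observed numerically that the velocity autocorrelation of a particle decays only like $t^{-d/2}$ in dimension $d$. Kinetic and mode-coupling theories \cite{DC70,EHL70} traced this \emph{long-time tail} to momentum conservation. They predict that in the plane the self-diffusion coefficient and the viscosity are infinite, however dilute the fluid. The expected rate of divergence is $\sqrt{\log t}$ \cite{FNS77}.

Rigorous results concern three kinds of simplified models. The first is the stochastic lattice gas with finitely many velocities. Its viscosity is finite for $d=3$ \cite{EMY96}, and Landim, Ram\'irez and Yau \cite{LRY05} proved a $\log\log t$ lower bound for $d=2$; this is the result closest to ours. The second is a passive tracer in a prescribed Gaussian flow, where the bounds $\log\log t$ and $\log t$ of \cite{TV12} have been sharpened to $\sqrt{\log t}$ \cite{CHT22,CMOW22,ABK24}. The third is a lattice of oscillators with conservative noise, where anomalous heat conduction is known for harmonic and exponential interactions \cite{BBO09,BG14}.

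For particles that move in the continuum and interact through a potential, with or without noise, we know of no proof that either coefficient diverges in the plane. Derivations through the Boltzmann equation do not reach the question, because they send the volume fraction to zero (see the survey \cite{BGSS26}). Our aim is to prove both divergences for such a system, and to show that they are absent when $d\ge3$.

Let $d\ge2$, let $L$ be a large integer, and consider particles on the torus $\R^d/L\Z^d$ governed by
\begin{subequations}\label{eq:model}
\begin{align}
dx_i&=v_i\,dt,\\
dv_i&=-\sum_{j\ne i}\nabla V(x_{ij})\,dt-\sum_{j\ne i}\Gamma_L(x_{ij})(v_i-v_j)\,dt+\sum_{j\ne i}\sqrt{2\Gamma_L(x_{ij})}\,dB_{ij}.
\end{align}
\end{subequations}
Here $x_{ij}=x_i-x_j$, the $B_{ij}=-B_{ji}$, $i<j$, are independent Brownian motions in $\R^d$, and $\Gamma_L$ is the periodization of a function $\Gamma$. We assume throughout:
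\begin{itemize}
\item[(H1)] $V$ is smooth, radial, nonnegative and supported in the unit ball.
\item[(H2)] $\Gamma$ is an even Schwartz function with values in the symmetric matrices, and $\Gamma(x)\ge\phi(|x|)\,x\otimes x$, where $\phi(r)=c_0e^{-C_0r}$ for some $c_0,C_0>0$.
\end{itemize}
For scalar $\Gamma$ the second sum is the alignment force of Cucker and Smale \cite{CS07}. For $\Gamma(x)$ proportional to $x\otimes x$, system \eqref{eq:model} is dissipative particle dynamics \cite{HK92,EW95}, to which kinetic theory under molecular chaos assigns finite transport coefficients in every dimension \cite{MBE97}. The dynamics is Galilean invariant and conserves momentum.

We start \eqref{eq:model} from the invariant Gibbs measure $\mu$ of activity $z$. On configurations of $N$ particles it is proportional to
\[
\frac{z^N}{N!}\,e^{-U(x)}dx\;(2\pi)^{-dN/2}e^{-|v|^2/2}dv,\qquad U(x)=\sum_{i<j}V(x_{ij}).
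\]
With superscripts denoting Cartesian components, the shear stress is
\[
\Sigma=\sum_iv_i^1v_i^2-\sum_{i<j}\partial_1V(x_{ij})\,x_{ij}^2 .
\]
The self-diffusion coefficient and the viscosity on the time scale $1/\lambda$ are
\[
D_L(\lambda)=\frac1{\E N}\int_0^\infty e^{-\lambda t}\,\E\sum_kv_k^1(t)v_k^1(0)\,dt,\qquad
\eta_L(\lambda)=\frac1{L^d}\int_0^\infty e^{-\lambda t}\,\E\,\Sigma(t)\Sigma(0)\,dt .
\]
We show that for $z\le z_0(d,V)$, for small $\lambda$, and for all $L\ge L_0(\lambda)$,
\begin{equation}\label{eq:main}
\begin{aligned}
c\log\log\tfrac1\lambda\;\le\;D_L(\lambda),\ \eta_L(\lambda)&\le C\log\tfrac1\lambda&&\text{if }d=2,\\
D_L(\lambda),\ \eta_L(\lambda)&\le C&&\text{if }d\ge3 .
\end{aligned}
\end{equation}
The threshold $z_0$ does not depend on $\Gamma$, so the friction and the noise may be arbitrarily weak. If $V=0$, every $z$ is allowed.

The central object is the alignment operator
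\[
(\cA g)_i=\sum_{j}\Gamma_L(x_{ij})(g_i-g_j),\qquad g\in(\R^d)^N,
\]
which annihilates constants. We take our key idea from Fetecau, Sun and Tan \cite{FST16}, who met this degeneracy in a zero-inertia limit. They observed that on a bounded group the alignment weight dominates a constant, and that once the momentum is fixed, this constant alone makes the operator invertible. A bounded part of a fluid has no fixed momentum. We therefore use their argument on small groups of particles, and pass the leftover momentum from each length scale to the next. The total cost is finite for $d\ge3$ and logarithmic for $d=2$, and this one estimate leads to both sides of \eqref{eq:main}.

The paper is arranged as follows. Section \ref{sec:res} expresses $D_L$ and $\eta_L$ through a resolvent equation. Section \ref{sec:inv} carries out the multiscale inversion of $\cA$, with Theorem \ref{thm:inv} as its outcome.

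A second difficulty has no analogue in lattice gases. The noise acts on velocities only, so it does not see the potential part of the stress. In Section \ref{sec:flow} we write that part as the divergence of an almost local vector field on configuration space, which lets us trade it for a function of the velocities. The bounds \eqref{eq:main} are Theorems \ref{thm:upper} and \ref{thm:lower}. Their consequences for the motion of a tagged particle are drawn in Section \ref{sec:time}.

Several tools come from earlier work. Testing the resolvent equation against quadratic functions of the conserved fields is the method of \cite{LQSY04,LRY05}. Reaching functions of the positions through a divergence equation is familiar from hypocoercivity \cite{DMS15,CLW23}. The cluster rotation in Section \ref{sec:flow} is modelled on the Monte Carlo algorithm of Dress and Krauth \cite{DK95}.

Finally, we comment on what is not proved. As in \cite{OVY93}, noise is essential, and the purely Hamiltonian case remains open. As in \cite{FST16}, the alignment must act at all distances. Its weight may decay exponentially, but the compactly supported weights common in simulations are not covered. The exact rate $\sqrt{\log t}$ lies between our two bounds, and we do not obtain it.

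\section{The resolvent equation}\label{sec:res}

This section fixes notation and collects standard facts. Constants $c,C$ may depend on $d,V,\Gamma,z$, but not on $\lambda$ or $L$. We always take $0<\lambda\le1/4$ and $L\ge L_0(\lambda)$. The norm of $L^p(\mu)$ is $\|\cdot\|_p$.

\subsection{The Gibbs measure}
Divide the torus into cells $Q_a=a+[0,1)^d$, $a\in\Z_L^d$, and let $N_\Delta$ count the particles in a set $\Delta$. Given the particles outside $\Delta$, those inside have a Gibbs law with nonnegative energy, whose partition function lies in $[1,e^{z|\Delta|}]$. Hence
\begin{equation}\label{eq:poisson}
\mu(N_\Delta=m)\le (z|\Delta|)^m/m! .
\end{equation}
Next, take $k$ cells at mutual distances greater than one, and let $\Delta$ be their unit neighbourhood. Consider the configurations with one particle in each of these cells and no other particle in $\Delta$. They show that
\begin{equation}\label{eq:occ}
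\mu(\text{the $k$ cells are occupied}\mid\text{particles outside }\Delta)\ge z^ke^{-z|\Delta|}.
\end{equation}
In particular $cL^d\le\E N\le CL^d$.

A \emph{tensor of order $n$} is an array $g=(g_{i_1\dots i_n})$, indexed by particles, whose entries lie in $(\R^d)^{\otimes n}$ and depend on the positions. We write $|g|$ and $g\cdot g'$ for the Euclidean norm and product, and $\cA_l$ for $\cA$ acting on the $l$-th index. For $A=(a_1,\dots,a_n)$, let $g[A]$ be the sum of $|g_{i_1\dots i_n}|$ over $x_{i_1}\in Q_{a_1},\dots,x_{i_n}\in Q_{a_n}$. By \eqref{eq:poisson}, the variable $\sup_{y\in Q_a}\sum_j|\Gamma_L(y-x_j)|$ has bounded moments. H\"older's inequality then gives the crude bound
\begin{equation}\label{eq:crude}
\E\big[\lambda|g|^2+g\cdot\cA_1g\big]\le C\sum_A\|g[A]\|_4^2 .
\end{equation}

\subsection{The generator}
The generator of \eqref{eq:model} is $\cL=\cH+\mathcal S$, where
\[
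\cH=v\cdot\nabla_x-\nabla U\cdot\nabla_v,\qquad \mathcal S=(\nabla_v-v)\cdot\cA\nabla_v .
\]
In $L^2(\mu)$ the operator $\cH$ is antisymmetric, and $\mathcal S$ is symmetric with Dirichlet form $\cD(f,f')=\E\,\nabla_vf\cdot\cA\nabla_vf'$. Put $\|f\|_{1,\lambda}^2=\lambda\|f\|_2^2+\cD(f,f)$.

For fixed $N$ and $L$ the coefficients of \eqref{eq:model} are smooth, since $\Gamma_L$ is positive definite. The diffusion coefficients are bounded, and the drift and its derivatives grow at most linearly in $v$. The smooth functions whose derivatives of each order grow at most exponentially in $v$ are therefore preserved by the semigroup, and form a core. So for $J\in L^2(\mu)$ the function $h=(\lambda-\cL)^{-1}J$ satisfies
\begin{equation}\label{eq:res}
\langle J,h\rangle=\|h\|_{1,\lambda}^2,\qquad
\langle J,f\rangle=\lambda\langle h,f\rangle+\cD(h,f)+\langle h,\cH f\rangle .
\end{equation}
The second identity applies to every $f$ that is a polynomial in $v$ with smooth coefficients for each $N$, provided $\|f\|_{1,\lambda}$ and $\|\cH f\|_2$ are finite.

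We use \eqref{eq:res} in two cases. In the \emph{viscous case}, $J=\Sigma$ and $\|h\|_{1,\lambda}^2=L^d\eta_L(\lambda)$. In the \emph{tagged case}, $J$ is the family $(v_k^1)_{k\le N}$, and $h=(h_k)$, $f=(f_k)$ are families too. Scalar products then include a sum over $k$, and $\|h\|_{1,\lambda}^2=(\E N)\,D_L(\lambda)$.

For a tensor $g$ of order $n$, let $I_n(g)$ be the Hermite polynomial in $v$ with leading part $g\cdot v^{\otimes n}$. Thus $I_1(g)=g\cdot v$ and $I_2(g)=v\cdot gv-\operatorname{tr}g$. Expanding $h=\sum_nI_n(g_n)$ with symmetric $g_n$, we have
\begin{equation}\label{eq:hermite}
\|h\|_{1,\lambda}^2=\sum_nn!\,\E\big[\lambda|g_n|^2+n\,g_n\cdot\cA_1g_n\big],\qquad
\langle h,I_n(\psi)\rangle=n!\,\E\,g_n\cdot\psi .
\end{equation}
The recursion for Hermite polynomials gives, for smooth symmetric $g$,
\begin{equation}\label{eq:H}
\cH I_n(g)=I_{n+1}(\nabla g)+nI_{n-1}(\dmu g),\qquad
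\dmu g=e^U\sum_i\nabla_{x_i}\cdot\big(e^{-U}g_{i\,\cdots}\big).
\end{equation}
In $\nabla g$, the index of differentiation is placed first.

\section{Inversion of the alignment operator}\label{sec:inv}

In this section we bound the entries of a tensor by its alignment energy. We begin with a bounded group of particles and then pass to larger scales.

\subsection{A bounded group}
The first statement adapts \cite[Proposition 2.1]{FST16}. Since $\Gamma$ may be of rank one, we must fix the angular momentum as well as the momentum. A \emph{rigid field} is an affine map of $\R^d$ with antisymmetric gradient.

\begin{Proposition}\label{prop:local}
Let $x_1,\dots,x_m\in\R^d$ have diameter at most $\ell$ and mean $\bar x$. Suppose $\sum_i(x_i-\bar x)\otimes(x_i-\bar x)\ge\tau\,\mathrm{Id}$ with $\tau>0$. Then for any $g_1,\dots,g_m\in\R^d$ there is a rigid field $\varrho$ such that
\[
\sum_i|g_i-\varrho(x_i)|^2\le\frac1{\tau\phi(\ell)}\sum_{i<j}(g_i-g_j)\cdot\Gamma(x_{ij})(g_i-g_j).
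\]
\end{Proposition}

\begin{proof}
By (H2), the sum on the right is at least $\phi(\ell)\sum_{i<j}(x_{ij}\cdot(g_i-g_j))^2$. This expression does not change when a rigid field is subtracted from $g$. Subtract the best one in the sense of least squares, and take $\bar x=0$.

Let $(X,G)$ and $(X',G')$ be independent uniform samples from the pairs $(x_i,g_i)$, with expectation $\mathsf E$. The momentum and the angular momentum of $g$ now vanish. This means that $\mathsf EG=0$ and that $P=\mathsf E\,X\otimes G$ is symmetric. In
\[
(X-X')\cdot(G-G')=(X\cdot G+X'\cdot G')-(X\cdot G'+X'\cdot G)
\]
the two brackets are orthogonal. The mean square of the second is
\[
2\,\mathsf E(X\cdot G')^2+2\operatorname{tr}P^2\ge\frac{2\tau}m\,\mathsf E|G|^2.
\]
Multiplying by $m^2/2$ gives $\sum_{i<j}(x_{ij}\cdot(g_i-g_j))^2\ge\tau\sum_i|g_i|^2$.
\end{proof}

\subsection{Passage to large scales}
Call a site $b$ an \emph{anchor} if the cells $Q_b,Q_{b+10de_1},\dots,Q_{b+10de_d}$ are all occupied. The particles of lowest label in these cells form a uniformly nondegenerate simplex. Let $\ell_a$ be one plus the distance from $a$ to the nearest anchor. Applying \eqref{eq:occ} successively to $cr^d$ well separated sites, we get
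\[
\mu(\ell_a>r)\le Ce^{-cr^d},\qquad r\le L/4 .
\]
Let $\mathcal G$ be the event $\{\max_a\ell_a\le\sqrt L\}$. Set $\Xi_a=e^{(C_0+2)\ell_a}$ on $\mathcal G$, and $\Xi_a=\lambda^{-1/2}$ off $\mathcal G$. Since $d\ge2$ and $L\ge L_0(\lambda)$,
\begin{equation}\label{eq:Xi}
\|\Xi_a\|_8\le C .
\end{equation}
For $B=(b_1,\dots,b_n)$ write $\Xi_B=\prod_l\Xi_{b_l}$. On $(\Z_L^d)^n$ define, with a large constant $C_1$,
\[
G_n(X)=(1+|X|)^{1-nd}\,\One_{|X|\le C_1\lambda^{-1/2}} .
\]

\begin{Proposition}\label{prop:point}
Let $n\in\{1,2\}$. For each configuration and each tensor $g$ of order $n$ there are numbers $\delta_B\ge0$, depending measurably on the data, such that
\[
\sum_B\delta_B^2\le C\Big(\lambda|g|^2+\sum_{l\le n}g\cdot\cA_lg\Big),\qquad
|g_{i_1\dots i_n}|\le C\sum_BG_n(A-B)\,\Xi_B\,\delta_B .
\]
Here $A$ lists the cells of $x_{i_1},\dots,x_{i_n}$.
\end{Proposition}

\begin{proof}
Define Hilbert seminorms on $(\R^d)^N$ by
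\[
\mathsf n_b(g)^2=\sum_ie^{-|x_i-b|}|g_i|^2,\qquad
\mathsf d_b(g)^2=\lambda\,\mathsf n_b(g)^2+\sum_{i,j}e^{-|x_i-b|}(g_i-g_j)\cdot\Gamma_L(x_{ij})(g_i-g_j).
\]
They satisfy $\sum_b\mathsf n_b(g)^2\le C|g|^2$ and $\sum_b\mathsf d_b(g)^2\le C\,g\cdot(\lambda+\cA)g$. For $n=1$ take $\delta_b=\mathsf d_b(g)$. For $n=2$ take
\[
\delta_{(b,b')}=(\mathsf d_b\otimes\mathsf n_{b'})(g)+(\mathsf n_b\otimes\mathsf d_{b'})(g),
\]
with Hilbert tensor products. The first inequality follows. Off $\mathcal G$ the second holds because $|g_{i_1\dots i_n}|\le C\lambda^{-1/2}\delta_A$. From now on we work on $\mathcal G$.

\step1 We interpolate a vector $g\in(\R^d)^N$. Let $g^b$ be the affine map, defined near $b$, that agrees with $g$ on the simplex of an anchor nearest to $b$. Choose $\vartheta\in C_c^\infty$ with $\sum_b\vartheta(\cdot-b)=1$, and set
\[
\tilde g=\sum_b\vartheta(\cdot-b)\,g^b,\qquad \varepsilon=\tfrac12(\nabla\tilde g+\nabla\tilde g^{T}).
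\]
Within a bounded distance of $b$, the field $\tilde g$ depends on boundedly many particles. They lie within $\ell_b+C$ of $b$ and include an anchor simplex. The corresponding coefficients and their gradients are $O(\ell_b)$, and affine fields are reproduced exactly.

Let $\theta$ be a smooth radial probability density supported in the unit ball, and $\theta_r=r^{-d}\theta(\cdot/r)$. For $y,x_i\in Q_b$, both $\varepsilon(y)$ and $g_i-\theta_2*\tilde g(x_i)$ vanish when $g$ is rigid on the particles involved. Proposition \ref{prop:local} applies to these particles with $\tau\ge c$ and $\ell=2\ell_b+C$. We obtain
\begin{equation}\label{eq:interp}
|\tilde g(y)|\le C\,\Xi_b\,\mathsf n_b(g),\qquad
|\varepsilon(y)|+|g_i-\theta_2*\tilde g(x_i)|\le C\,\Xi_b\,\mathsf d_b(g).
\end{equation}

\step2 Choose $m_*$ with $\lambda^{-1/2}\le2^{m_*}<2\lambda^{-1/2}$. Define
\[
P_0=\mathrm{Id},\qquad (P_mg)_i=\theta_{2^m}*\tilde g(x_i)\quad(1\le m\le m_*),\qquad P_{m_*+1}=0 .
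\]
We claim that for $x_i\in Q_a$ and $0\le m\le m_*$,
\[
(P_mg)_i=\sum_{|b-a|\le C2^m}\Lambda_b(g),\qquad (P_mg-P_{m+1}g)_i=\sum_{|b-a|\le C2^m}\Lambda_b'(g),
\]
where $\Lambda_b,\Lambda_b'$ are linear maps, depending on $i$ and $m$, with
\begin{equation}\label{eq:Lambda}
|\Lambda_b(g)|\le C2^{-md}\,\Xi_b\,\mathsf n_b(g),\qquad|\Lambda'_b(g)|\le C2^{m(1-d)}\,\Xi_b\,\mathsf d_b(g).
\end{equation}
The first bound is trivial for $m=0$. Otherwise it follows from \eqref{eq:interp} by splitting the convolution into cells. The second is \eqref{eq:interp} when $m=0$. When $m=m_*$ it follows from the first, as $\mathsf n_b\le2^{m_*}\mathsf d_b$.

For the remaining $m$, note that $\theta_1-\theta_2$ is radial with integral zero. By Newton's theorem it equals $\Delta\Theta$ for some $\Theta\in C_c^\infty$. Moreover $\Delta\tilde g=2\operatorname{div}\varepsilon-\nabla\operatorname{tr}\varepsilon$. With $r=2^m$ this gives
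\[
(\theta_r-\theta_{2r})*\tilde g=r^{2-d}\,\Theta(\cdot/r)*(2\operatorname{div}\varepsilon-\nabla\operatorname{tr}\varepsilon).
\]
Move the derivative onto $\Theta$, split into cells and use \eqref{eq:interp}. The claim follows.

\step3 For $n=1$, write $\mathrm{Id}=\sum_{m=0}^{m_*}(P_m-P_{m+1})$. For $n=2$, write
\[
\mathrm{Id}\otimes\mathrm{Id}=\sum_{m=0}^{m_*}\big[(P_m-P_{m+1})\otimes P_m+P_{m+1}\otimes(P_m-P_{m+1})\big].
\]
Bounds between Hilbert seminorms multiply under tensor products. So by \eqref{eq:Lambda}, the $m$-th term contributes at most $C2^{m(1-nd)}\sum_{|B-A|\le C2^m}\Xi_B\delta_B$. Summing over $m$ completes the proof.
\end{proof}

We now average over configurations. We also allow a further particle index $k$, placed last, on which $\cA$ is not required to act. We call it the \emph{spectator}.

\begin{Theorem}[Multiscale inversion]\label{thm:inv}
Let $n\in\{1,2\}$, and let $g,\psi$ have $n$ indices and a spectator. Put $\alpha_p(A)=\|\psi[A,p]\|_4$, where $p$ is the cell of the spectator. Then
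\[
|\E\,g\cdot\psi|^2\le C\;\E\Big[\lambda|g|^2+\sum_{l\le n}g\cdot\cA_lg\Big]\;\sum_p\|G_n*\alpha_p\|_{\ell^2}^2 .
\]
The same holds without a spectator, with $p$ omitted.
\end{Theorem}

\begin{proof}
Apply Proposition \ref{prop:point} for each $k$, and for each Cartesian component attached to $k$. Let $\delta_{B,p}^2$ be the sum of the resulting $\delta_B^2$ over $x_k\in Q_p$. By H\"older's inequality and \eqref{eq:Xi},
\[
|\E\,g\cdot\psi|\le C\sum_{A,B,p}G_n(A-B)\,\E\big[\psi[A,p]\,\Xi_B\,\delta_{B,p}\big]
\le C\sum_{B,p}(G_n*\alpha_p)(B)\,\|\delta_{B,p}\|_2 .
\]
The Cauchy--Schwarz inequality in $(B,p)$ gives the result.
\end{proof}

\section{The potential stress as a divergence}\label{sec:flow}

In this section we solve a divergence equation on configuration space. Let $O$ be the rotation by $\pi/2$ in the $(e_1,e_2)$-plane; it is a symmetry of the torus. Call a smooth matrix field $M$ on the torus \emph{odd} if
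\[
Or\cdot M(y)Or=-\,r\cdot M(y)r\qquad\text{for all }y\text{ and }r .
\]
The constant $e_1\otimes e_2$ is odd. When $d=2$, so is every traceless field. Define
\[
W[M]=\frac12\sum_{i\ne j}\int_0^1\nabla V(x_{ij})\cdot M(x_j+tx_{ij})\,x_{ij}\,dt .
\]
Then $\Sigma=\sum_iv_i^1v_i^2-W[e_1\otimes e_2]$, and for a vector field $u$,
\begin{equation}\label{eq:Wu}
W[\nabla u]=\sum_iu(x_i)\cdot\nabla_{x_i}U .
\end{equation}

\begin{Proposition}\label{prop:flow}
There is $z_0=z_0(d,V)>0$ with the following property. For $z\le z_0$ and $2\le n_0\le L^{1/3}$, there are a smooth tensor $\beta[M]$ of order one and a scalar $W'[M]$, both linear in $M$, such that:
\begin{itemize}
\item[(a)] If $M$ is odd, then $\dmu\beta[M]=W[M]-W'[M]$.
\item[(b)] Both $\beta[M]$ and $\nabla\beta[M]$ are sums of terms indexed by $a\in\Z_L^d$ and $2\le n\le n_0$. An entry of the term $(a,n)$ vanishes unless the particles indexing it lie within $Cn^2$ of $a$. The entries are integrals of $M$ and $\nabla M$ against random measures on $Q_a$. The total variations of these measures add up to at most $Y_{a,n}$, where $\|Y_{a,n}\|_8\le Ce^{-n}$.
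\item[(c)] $W'[M]$ is the integral of $M$ against a random measure whose total variation $Y_a'$ on $Q_a$ satisfies $\|Y_a'\|_8\le Ce^{-n_0}$.
\end{itemize}
If $V=0$, this holds for every $z$, with $\beta=0$ and $W'=0$.
\end{Proposition}

\begin{proof}
The last assertion is clear. In the rest of the proof $z\le1$, and constants depend only on $d$ and $V$.

\step1 \emph{A map that reverses the sign.} Fix $t$ and two labels $i_1,i_2$ with $|x_{i_1i_2}|<2$. Put
\[
y=x_{i_2}+tx_{i_1i_2},\qquad\sigma=\nabla V(x_{i_1i_2})\cdot M(y)\,x_{i_1i_2}.
\]
Take a smooth radial function $q$ with $\One_{|x|\le1}\le q\le\One_{|x|<2}$. Join each pair $i,j$ independently with probability
\[
q_{ij}=1-\prod_{k=0}^3\Big(1-q\big((x_i-y)-O^k(x_j-y)\big)\Big).
\]
This number is symmetric in $i,j$, and it does not change when either particle is turned by $\pi/2$ about $y$. Let $\chi_I(x)$ be the probability that the component of $i_1$ is $I$. The functions $\chi_I$ are smooth and add up to one. Where $\sigma\neq0$, the component contains $i_2$.

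Insert $1=\sum_I\chi_I$ into $W[M]$, and let $W'[M]$ collect the terms with $|I|>n_0$. Then
\begin{equation}\label{eq:split}
W[M]-W'[M]=\sum_{n=2}^{n_0}\frac1{2(n-2)!}\sum_{(i_1,\dots,i_n)}\int_0^1\sigma\chi_I\,dt,
\end{equation}
where the labels are distinct and $I=\{i_1,\dots,i_n\}$.

Let $\cR$ turn the particles of $I$ by $\pi/2$ about $y$, leaving the others fixed. It preserves $y$ and $\chi_I$. Suppose $|x_{i_1i_2}|\le1$ and $\chi_I\ne0$. Then the particles of $I$ lie within $2n$ of $y$. They do not interact with the other particles, either before or after the turn, so $U\circ\cR=U$. For odd $M$, the function $F=\sigma\chi_Ie^{-U}$ therefore satisfies $F\circ\cR=-F$.

\step2 \emph{A path from the identity to $\cR$.} Turning all of $I$ at once could drive two dense groups through each other, at an energy cost quadratic in their size. We use three stages instead.
\begin{itemize}
\item[(i)] For $m=3,\dots,n$ in turn, slide particle $i_m$ along the vector $10nm\,e_1$.
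\item[(ii)] Turn $i_1,i_2$ continuously by $\pi/2$ about $y$, and each other $i_m$ about $y+10nm\,e_1$.
\item[(iii)] For $m=3,\dots,n$ in turn, slide $i_m$ along $-10nm\,e_1$.
\end{itemize}
Each slide, and stage (ii), takes unit time. This defines maps $\Psi_s$, $0\le s\le 2n-3$, on the open set where $|x_{i_1i_2}|<2$ and $|x_i-y|<3n$ for $i\in I$. That set contains the support of $F$. The maps join the identity to $\cR$, and their velocity field $X_s$ has entries $O(n^2)$.

Use as coordinates $y$, $x_{i_1i_2}$, the vectors $x_{i_m}-y$ for $m\ge3$, and the remaining positions. Then $\Psi_s$ fixes $y$ and acts on each of the other variables by a Euclidean motion, so it preserves volume. Hence $F_s=F\circ\Psi_s^{-1}$, extended by zero, is smooth in $x$ and solves $\partial_sF_s+\operatorname{div}(F_sX_s)=0$. For odd $M$ its final value is $-F$, so $2F=\operatorname{div}\int F_sX_s\,ds$. By \eqref{eq:split}, part (a) holds with
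\begin{equation}\label{eq:beta}
\beta[M]=\sum_{n=2}^{n_0}\frac1{4(n-2)!}\sum_{(i_1,\dots,i_n)}\int_0^1\!\!\int_0^{2n-3}e^{U}F_sX_s\,ds\,dt .
\end{equation}

\step3 \emph{Pointwise bounds.} In \eqref{eq:beta}, and in the formula obtained by differentiating it, let the term $(a,n)$ be the part with $|I|=n$ and $y\in Q_a$. It has the form and the support stated in (b). It remains to bound its size.

Fix $a,n,s$. Suppose a tuple contributes at the configuration $x$, and let $x'=\Psi_s^{-1}x$. Since $\chi_I\ge0$, its gradient vanishes at its zeros. So $\chi_I(x')\ne0$, also in the differentiated formula. Let $\xi_m$ be the site of the cell containing $x'_{i_m}$.

Call two sites $b,b'$ adjacent if $|(b-a)-O^k(b'-a)|\le C$ for some $k$. This graph has bounded degree, and $\{a,\xi_1,\dots,\xi_n\}$ is connected in it. Hence at most $C^n$ multisets $\{\xi_1,\dots,\xi_n\}$ can occur. Let $\xi!$ be the product of the factorials of the multiplicities in the sequence $\xi$. Summing over all orderings of these multisets, we get
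\begin{equation}\label{eq:animals}
\sum_\xi\xi!\le C^nn! .
\end{equation}

Given $\xi$, the unit neighbourhood of $x_{i_m}$ lies in a ball $\Delta_m$ of radius $C$ that depends only on $a,n,s,m,\xi_m$. Say that $m$ is \emph{at home} if we are in stage (i) and $i_m$ has not moved, or in stage (iii) and $i_m$ has reached its final position. Otherwise $m$ is \emph{away}. The balls of the indices that are away have bounded overlap. For indices at home the ball depends on $m$ only through $\xi_m$, and the balls belonging to distinct sites have bounded overlap.

Let $\Delta$ be the union of the $\Delta_m$ and of the balls of radius $C$ about the points $a+O^k(\xi_m-a)$. Then $|\Delta|\le Cn$ and $N_\Delta\ge n$, and the following three facts hold.
\begin{itemize}
\item Deleting from $x$ the particles that are away leaves a subconfiguration of $x'$ or of $\cR x'$. As $V$ is nonnegative and bounded, $U(x)\le U(x')+CN_\Delta$.
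\item The integrand equals $e^{U(x)-U(x')}(\sigma\chi_I)(x')X_s(x)$ and involves only particles in $\Delta$. Since $\chi_I$ is affine in each $q_{ij}$ with slope at most one, differentiation costs at most a fixed power of $CN_\Delta$.
\item The number of tuples compatible with $\xi$ is at most $\prod_mN_{\Delta_m}\le\xi!\,e^{CN_\Delta}$. Here we use $N^k\le k!\,e^N$ and the bounded overlaps.
\end{itemize}
We may therefore take
\[
Y_{a,n}=\frac1{n!}\sum_\xi\xi!\int_0^{2n-3}C^{N_\Delta}\One_{N_\Delta\ge n}\,ds ,
\]
where the sets $\Delta=\Delta(a,n,s,\xi)$ are deterministic.

\step4 \emph{Moments.} By \eqref{eq:poisson} and $|\Delta|\le Cn$,
\[
\E\,C^{8N_\Delta}\One_{N_\Delta\ge n}\le\sum_{m\ge n}\frac{(C'zn)^m}{m!}\le\sum_{m\ge n}(C'ez)^m .
\]
For small $z$, Minkowski's inequality and \eqref{eq:animals} give $\|Y_{a,n}\|_8\le C^nz^{n/8}\le e^{-n}$. This proves (b).

Finally, $Y'_a$ is at most $C$ times the square of the number of particles within distance one of $Q_a$. It vanishes unless the cells of one of the at most $C^{n_0}$ multisets of size $n_0$ above contain $n_0$ particles or more. That event has probability at most $(Cz)^{n_0}$. Part (c) follows from H\"older's inequality, after decreasing $z_0$.
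\end{proof}

We use the proposition to lift planar flows. Let $d=2$, and for a smooth vector field $u$ set
\[
(\cT u)_i=u(x_i)+\beta[\nabla u]_i .
\]
By \eqref{eq:Wu} and part (a),
\begin{equation}\label{eq:lift}
\dmu\cT u=-W'[\nabla u]\qquad\text{whenever }\operatorname{div}u=0 .
\end{equation}
We regard $u(x_i)\One_{x_i\in Q_a}$ as the term $(a,1)$ of $\cT u$, and $\delta_{ij}\nabla u(x_i)\One_{x_i\in Q_a}$ as the term $(a,1)$ of $\nabla\cT u$. For these we put $Y_{a,1}=CN_{Q_a}$. The terms $(a,1)$ of $\cT u$ are the only ones in which $u$ appears undifferentiated.

\section{Bounds on the transport coefficients}

We now combine Theorem \ref{thm:inv} with Proposition \ref{prop:flow} to prove \eqref{eq:main}.

\subsection{Upper bounds}
Let $\omega_d(\lambda)=\log(1/\lambda)$ for $d=2$, and $\omega_d(\lambda)=1$ for $d\ge3$.

\begin{Theorem}[Upper bounds]\label{thm:upper}
Assume (H1) and (H2), and that $z\le z_0$ or $V=0$. Then for $0<\lambda\le1/4$ and $L\ge L_0(\lambda)$,
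\[
D_L(\lambda)+\eta_L(\lambda)\le C\,\omega_d(\lambda).
\]
\end{Theorem}

\begin{proof}
By \eqref{eq:res}, it suffices to show in both cases that
\begin{equation}\label{eq:goal}
|\langle J,h\rangle|\le C\,(L^d\omega_d)^{1/2}\,\|h\|_{1,\lambda}.
\end{equation}
In the tagged case $J_k=I_1(\psi_{\cdot k})$ with $\psi_{ik}=\delta_{ik}e_1$, so $\alpha_p(a)\le C\One_{a=p}$. Since $\|G_1\|_{\ell^2}^2\le C\omega_d$, the bound \eqref{eq:goal} follows from \eqref{eq:hermite} and Theorem \ref{thm:inv}.

In the viscous case take $M=e_1\otimes e_2$ and $n_0=\lfloor L^{1/3}\rfloor$. By \eqref{eq:H} and Proposition \ref{prop:flow}(a),
\[
\Sigma=I_2(\psi)-\cH I_1(\beta)-W',\qquad\psi_{ij}=\delta_{ij}\,e_1\otimes e_2+(\nabla\beta)_{ij}.
\]
We treat the three terms from right to left. For large $L$ we have $\|W'\|_2\le CL^de^{-n_0}\le\sqrt\lambda$, so $|\langle h,W'\rangle|\le\|h\|_{1,\lambda}$.

Next, $\langle\Sigma,I_1(\beta)\rangle=0$ by parity in $v$. Hence \eqref{eq:res}, \eqref{eq:crude} and Proposition \ref{prop:flow}(b) give
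\[
|\langle h,\cH I_1(\beta)\rangle|\le\|h\|_{1,\lambda}\|I_1(\beta)\|_{1,\lambda}\le CL^{d/2}\|h\|_{1,\lambda}.
\]

Lastly, by part (b) again, $\|\psi[a,a']\|_4$ is bounded by a sum of translates of $\One_{a=a'}$ whose coefficients add up to at most $C$. The convolution of $G_2$ with $\One_{a=a'}$ is at most $C(1+|a-a'|)^{1-d}$, and it vanishes for $|a-a'|>C\lambda^{-1/2}$. Its squared $\ell^2$ norm is therefore at most $CL^d\omega_d$. Theorem \ref{thm:inv}, without a spectator, bounds $\langle h,I_2(\psi)\rangle$ as required.
\end{proof}

\subsection{Divergence in two dimensions}
For the lower bound we test the resolvent equation against an incompressible flow that is uniform near a given particle and decays slowly away from it. Momentum conservation makes the alignment energy of this flow depend only on its gradient, which can be made small in the plane.

\begin{Theorem}[Divergence of the transport coefficients]\label{thm:lower}
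Let $d=2$. Under the assumptions of Theorem \ref{thm:upper}, there are $c,\lambda_0>0$ such that for $0<\lambda\le\lambda_0$ and $L\ge L_0(\lambda)$,
\[
D_L(\lambda)\ge c\log\log\tfrac1\lambda,\qquad\eta_L(\lambda)\ge c\log\log\tfrac1\lambda .
\]
\end{Theorem}

\begin{proof}
We treat the two cases together, in five steps.

\step1 \emph{The profile.} Set
\[
n_0=\lceil\log\tfrac1\lambda\rceil,\qquad R_0=(\log\tfrac1\lambda)^3,\qquad R_1=\lambda^{-1/4},\qquad\kappa=\log\log R_1-\log\log R_0 .
\]
As $\lambda\to0$ we have $\kappa\sim\log\log(1/\lambda)$ and $n_0^2=o(R_0)$. Take a smooth $\zeta_0$ equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. Let $\zeta(y)=1$ for $|y|\le R_0$, and otherwise
\[
\zeta(y)=\zeta_0\big(\kappa^{-1}(\log\log|y|-\log\log R_0)\big).
\]
With $y=(y^1,y^2)$ and $\nabla^\perp=(-\partial_2,\partial_1)$, define
\[
K=-\nabla^\perp(y^2\zeta)\quad\text{(tagged case)},\qquad
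K=-\nabla^\perp\otimes\nabla^\perp(y^1y^2\zeta)\quad\text{(viscous case)}.
\]
In both cases $K$ is uniformly bounded, divergence free and supported in $|y|\le R_1$. On $|y|\le R_0$ it equals $e_1$ in the tagged case, and $e_1\otimes e_2+e_2\otimes e_1$ in the viscous case.

Let $y\in Q_a$ and $y'\in Q_{a'}$. The derivatives of $K$ of orders one to three at $y-y'$ vanish if $|a-a'|<R_0/2$. They are always bounded by $Cw(a-a')$, where
\[
w(a)=\frac{\One_{|a|\le2R_1}}{\kappa\,(2+|a|)\log(2+|a|)} .
\]
This weight satisfies
\begin{equation}\label{eq:w}
\sum_aw(a)\le CR_1,\qquad\sum_aw(a)^2\le\frac C{\kappa^2},\qquad\sum_{a,b}\frac{w(a)w(b)}{(1+|a-b|)^2}\le\frac C\kappa .
\end{equation}
Only the last bound needs comment. Split the sum over $b$ into $|b|\le|a|/2$, $|b|\ge2|a|$ and the rest. Each part of $\sum_bw(b)(1+|a-b|)^{-2}$ is at most $C\kappa^{-1}(2+|a|)^{-1}$. The sum over $a$ is then at most $C\kappa^{-2}\log\log R_1\le C/\kappa$.

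\step2 \emph{The test function.} Apply $\cT$ to $K(y-y')$ in the variable $y$, and $\cT'$ in the variable $y'$:
\[
\Phi=(\Phi_{ik})=(\cT\otimes\cT')K .
\]
In the viscous case we take $\cT'=\cT$ and $f=I_2(\Phi)$. The tensor $\Phi$ is symmetric, because $K$ is even and symmetric. In the tagged case $\cT'$ is evaluation at the points $x_k$, so it has only terms $(a',1)$, and $f_k=I_1(\Phi_{\cdot k})$.

Expand both factors into their terms. The terms with $n=n'=1$ add up to $\Phi^0_{ik}=K(x_{ik})$. Every other term of $\Phi$, and every term of $\nabla\Phi$, contains only derivatives of $K$ of orders one to three. Such a term, indexed by $(a,n)$ and $(a',n')$, has the following properties.
\begin{itemize}
\item[(P1)] It vanishes unless $|a-a'|\ge R_0/2$.
\item[(P2)] In its nonzero entries, $x_i$ is within $Cn^2$ of $a$ and $x_k$ is within $Cn'^2$ of $a'$. In $\nabla\Phi$, the particle $j$ of differentiation lies in the first region if $\cT$ is differentiated, and in the second if $\cT'$ is.
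\item[(P3)] The norms of its entries add up to at most $Cw(a-a')Y_{a,n}Y_{a',n'}$. The $L^4$ norm of this variable is at most $Cw(a-a')e^{-n-n'}$.
\end{itemize}
Since $n_0^2=o(R_0)$, the two regions in (P2) are disjoint. Thus $\Phi_{ii}=K(0)$. By \eqref{eq:hermite}, $\langle J,f\rangle$ equals $\E N$ in the tagged case and $2\E N$ in the viscous case. In particular
\begin{equation}\label{eq:pair}
\langle J,f\rangle\ge cL^2 .
\end{equation}

\step3 \emph{The energy of $f$.} By \eqref{eq:poisson}, $\lambda\E|\Phi^0|^2\le C\lambda R_1^2L^2=C\lambda^{1/2}L^2$.

Let $x_i\in Q_a$, $x_j\in Q_b$ and $x_k\in Q_p$. Then $|K(x_{ik})-K(x_{jk})|$ is at most $C$ times the sum of $w(\cdot-p)$ along a lattice path from $a$ to $b$, of length at most $C(1+|a-b|)$. We square, sum over $p$, and use \eqref{eq:poisson} and the decay of $\Gamma$. This gives
\[
\E\,\Phi^0\cdot\cA_1\Phi^0\le CL^2\sum_aw(a)^2.
\]
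By (P2) and (P3), $\|(\Phi-\Phi^0)[a,p]\|_4$ is bounded, as a function of $a-p$, by a sum of translates of $w$ whose coefficients add up to at most $C$. So \eqref{eq:crude} bounds the energy of $\Phi-\Phi^0$ by $CL^2\sum_a w(a)^2$ as well. By \eqref{eq:hermite} and \eqref{eq:w},
\begin{equation}\label{eq:energy}
\|f\|_{1,\lambda}\le CL/\kappa .
\end{equation}

\step4 \emph{The lower-order part of $\cH f$.} Let $r=(r_k)=\dmu\Phi$. By \eqref{eq:H},
\[
\cH f_k=I_2(\nabla\Phi_{\cdot k})+r_k\quad\text{(tagged case)},\qquad
\cH f=I_3(\nabla\Phi)+2I_1(r)\quad\text{(viscous case)}.
\]
In $r$, the terms in which the derivative falls on $\cT'$ vanish. Indeed they require $j=i$, whereas these two particles lie in disjoint regions. The remaining terms are given by \eqref{eq:lift}, applied in the variable $y$. Proposition \ref{prop:flow} then yields
\[
\|r[p]\|_2\le Ce^{-n_0}\sum_aw(a)\le C\lambda^{3/4}.
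\]
Hence $\E|r|^2\le CL^2\lambda^{3/2}$. As $\|h\|_2\le\lambda^{-1/2}\|h\|_{1,\lambda}$, the contribution of $r$ to $\langle h,\cH f\rangle$ is at most $CL\lambda^{1/4}\|h\|_{1,\lambda}$.

\step5 \emph{The leading part of $\cH f$.} By \eqref{eq:hermite}, the remaining contribution is a fixed multiple of $\E\,g\cdot\nabla\Phi$. Here $g=(g_{jik})$ is the second Hermite coefficient of $h_k$ in the tagged case, and the third coefficient of $h$ in the viscous case. We apply Theorem \ref{thm:inv} with indices $(j,i)$ and spectator $k$. The energy of $g$ that appears there is at most $\|h\|_{1,\lambda}^2$.

Fix the cell $p$ of the spectator, and fix $n,n'$. By (P2), the number of choices for $a'$, and for the offsets of the cells of $x_j,x_i$ from the centres of their regions, is polynomial in $n,n'$. For each choice, the sum over $a$ of the bound in (P3) is $Ce^{-n-n'}$ times a translate of one of the functions
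\[
\alpha'(b,b')=\One_{b=b'}\,w(b'),\qquad\alpha''(b,b')=\One_{b=0}\,w(b') .
\]
Consequently
\[
\|G_2*\alpha_p\|_{\ell^2}\le C\|G_2*\alpha'\|_{\ell^2}+C\|G_2*\alpha''\|_{\ell^2}.
\]
The supports are small compared with $L$, so we may compute in $\Z^4$, where $(G_2*G_2)(X)\le C(1+|X|)^{-2}$. The squares of both norms on the right are thus bounded by a multiple of the double sum in \eqref{eq:w}, and so by $C/\kappa$. There are $L^2$ cells $p$. Together with Step 4, this gives
\begin{equation}\label{eq:Hf}
|\langle h,\cH f\rangle|\le CL\kappa^{-1/2}\|h\|_{1,\lambda}.
\end{equation}

Property (P3) and Step 4 also show that $\cH f\in L^2(\mu)$, so $f$ is admissible in \eqref{eq:res}. Inserting \eqref{eq:pair}, \eqref{eq:energy} and \eqref{eq:Hf}, we find $cL^2\le CL\kappa^{-1/2}\|h\|_{1,\lambda}$. Therefore $\|h\|_{1,\lambda}^2\ge c\kappa L^2$, which is the assertion in both cases.
\end{proof}

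\begin{rmk}
For \eqref{eq:model} the viscosity is sometimes defined with the frictional stress $\Sigma'=-\sum_{i<j}x_{ij}^2\,e_1\cdot\Gamma(x_{ij})(v_i-v_j)$, summed over periodic images, added to or subtracted from either factor $\Sigma$. Gaussian integration by parts gives $|\langle\Sigma',f\rangle|^2\le CL^d\cD(f,f)$. By the first identity in \eqref{eq:res}, for $\cL$ and for its adjoint, such a change alters $\eta_L$ by $O(1+\sqrt{\eta_L})$. The bounds \eqref{eq:main} are not affected.
\end{rmk}

\section{Large time behaviour of a tagged particle}\label{sec:time}

In this section we restate the bounds on $D_L$ without the Laplace transform. Define the velocity autocorrelation and the mean square displacement by
\[
\mathcal C_L(t)=\frac1{\E N}\,\E\sum_kv_k^1(t)v_k^1(0),\qquad
m_L(t)=\frac1{\E N}\,\E\sum_k\Big(\int_0^tv_k^1(s)\,ds\Big)^2 .
\]
We have $|\mathcal C_L|\le1$, and $|\mathcal C_L'|\le C$ because $\E\sum_k|\cL v_k^1|^2\le CL^d$. Hence $\mathcal C_L$ has locally uniform limit points as $L\to\infty$.

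\begin{Corollary}[Superdiffusion and the long-time tail]
Under the assumptions of Theorem \ref{thm:upper}, let $t$ be large and $L\ge L_0(1/t)$. If $d\ge3$, then $m_L(t)\le Ct$. If $d=2$, then
\[
c\,t\log\log t\le\sup_{s\le t}m_L(s)\le C\,t\log t .
\]
Moreover, if $d=2$, every limit point $\mathcal C$ of $\mathcal C_L$ satisfies
\[
\limsup_{t\to\infty}\;(t\log t)\,\mathcal C(t)>0\qquad\text{and}\qquad\int_0^\infty|\mathcal C(t)|\,dt=\infty .
\]
\end{Corollary}

\begin{proof}
Let $\lambda=1/t$ and $m^*=\sup_{s\le t}m_L(s)$. By stationarity $\sqrt{m_L}$ is subadditive, so $m_L(s)\le(1+s/t)^2m^*$ for all $s$. Since $m_L''=2\mathcal C_L$,
\[
2t^2D_L(1/t)=\int_0^\infty e^{-s/t}m_L(s)\,ds\le5t\,m^* .
\]
Conversely, $J=\lambda h-\cL h$ in the tagged case. Along the process, $\int_0^sJ$ is therefore the sum of $\lambda\int_0^sh+h(0)-h(s)$ and a martingale of variance $2s\cD(h,h)$. For $s\le t$ its mean square is at most $Ct\|h\|_{1,\lambda}^2$, so $m^*\le CtD_L(1/t)$. The bounds on $m_L$ now follow from Theorems \ref{thm:upper} and \ref{thm:lower}.

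For $d=2$, dominated convergence gives $\int_0^\infty e^{-\lambda t}\mathcal C(t)\,dt\ge c\log\log(1/\lambda)$ for all small $\lambda$. So $\mathcal C$ is not integrable. If the upper limit in the statement were not positive, this integral would be bounded above by $o(\log\log(1/\lambda))$, a contradiction.
\end{proof}

Thus in the plane the velocity autocorrelation cannot decay faster than $1/(t\log t)$, which is the Alder--Wainwright tail up to a logarithm. The predicted asymptotics $\mathcal C(t)\asymp1/(t\sqrt{\log t})$ remains open for this model, as does the extension to dense interacting fluids and to alignment of finite range.

\end{document}
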